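\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}
\title[Gaps between zeros of $E(t)$]{Gaps between zeros of the error term in the mean square of the zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the error term $E(t)$ in the mean square of the Riemann zeta function keeps its sign on almost all intervals of length $o(\sqrt t)$. The largest gap between its zeros in $[T,2T]$ therefore has order exactly $\sqrt T$, which removes the factor $(\log T)^5$ from a theorem of Heath-Brown and Tsang. We deduce this from a H\"older estimate which is valid on most intervals of length $\sqrt T$. The same estimate holds in the divisor problem, where it answers a question of Tsang on small values. All results are unconditional.
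\end{abstract}

\maketitle

\section{Introduction}

The mean square of the Riemann zeta function on the critical line is given by the classical formula
\[
\int_0^t|\zeta(\tfrac12+iu)|^2du=t\Big(\log\frac{t}{2\pi}+2\gamma-1\Big)+E(t).
\]
Since the work of Atkinson \cite{A} the remainder $E(t)$ has been studied alongside the remainder in the divisor problem,
\[
\Delta(t)=\sum_{n\leqs t}d(n)-t(\log t+2\gamma-1).
\]
Both are typically of size $t^{1/4}$. We let $F$ stand for either function and write $\wt F(t)=t^{-1/4}F(t)$. Heath-Brown \cite{HB} showed that there is a bounded probability density $p$ such that
\begin{equation}\label{density}
\lim_{T\to\infty}\frac1T\,\mu\big(t\in[T,2T]:\wt E(t)\in J\big)=\int_Jp(v)\,dv
\end{equation}
for every interval $J$, where $\mu$ is Lebesgue measure.

A basic question about such a remainder is how long it can go without changing sign. Ivi\'c \cite{I large} and Heath-Brown--Tsang \cite{HBT} proved that for some constant $C$ and all large $T$,
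\begin{equation}\label{both signs}
F\text{ takes both positive and negative values in }[T,T+C\sqrt T].
\end{equation}
Computations of Ivi\'c and te Riele \cite{ItR} had suggested that for $E(t)$ the correct exponent might be as small as $1/4$. Heath-Brown and Tsang showed that it is in fact $1/2$, by finding many intervals of length $\gg\sqrt T(\log T)^{-5}$ in $[T,2T]$ which are free of sign changes. Their main tool was the maximal inequality
\begin{equation}\label{maximal}
\int_T^{2T}\max_{0\leqs u\leqs H}|E(t+u)-E(t)|^2dt\ll TH(\log T)^5,\qquad 2\leqs H\leqs \tfrac12\sqrt T,
\end{equation}
which they derived from a mean square estimate of Jutila \cite{J short}. To our knowledge the power of the logarithm has not been reduced since. It appears again, for example, in the localised results of Ivi\'c--Zhai \cite{IZ} for $\Delta(t)$.

In this paper we remove the logarithms altogether, so that \eqref{both signs} is sharp for $E(t)$ apart from the value of $C$.

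\begin{thm}\label{sign thm}
For $0<h\leqs1$ we have
\[
\limsup_{T\to\infty}\frac1T\,\mu\big(t\in[T,2T]:E\text{ has a zero in }[t,t+h\sqrt T]\big)\ll h^{1/200}.
\]
Moreover, there is a constant $c>0$ with the following property. For all large $T$ and either choice of sign, $[T,2T]$ contains $\gg\sqrt T$ disjoint intervals of length $c\sqrt T$ throughout which $\pm E(t)\geqs ct^{1/4}$.
\end{thm}

Together with \eqref{both signs} this determines the order of the largest gap and of the moments of the gaps.

\begin{cor}\label{gap cor}
Let $T$ be large and let $t_1<t_2<\cdots<t_K$ be the zeros of $E$ in $[T,2T]$. Then for fixed $\alpha\geqs1$,
\[
\max_{n<K}(t_{n+1}-t_n)\asymp\sqrt T,\qquad \sum_{n<K}(t_{n+1}-t_n)^\alpha\asymp T^{(\alpha+1)/2}.
\]
\end{cor}

Our substitute for \eqref{maximal} says that, on the scale $\sqrt T$, the function $\wt F$ is usually H\"older continuous up to an error which is a negative power of $T$. To state it we cover $[T,2T]$ by the overlapping intervals
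\[
I_j=[T+j\sqrt T,\;T+(j+3)\sqrt T],\qquad j\in\mathbb Z,\quad 0\leqs j\leqs\sqrt T.
\]

\begin{thm}\label{holder thm}
Let $F=E$ or $\Delta$, let $T$ be large and let $1\leqs L\leqs T^{1/4}$. Then for all but $O(\sqrt T L^{-1/100})$ values of $j$ we have
\[
\wt F(t)-\wt F(t')\ll Lh+h^{1/50}+T^{-1/200},\qquad h=\frac{|t-t'|}{\sqrt T},
\]
for all $t,t'\in I_j$. The implied constants are absolute.
\end{thm}

One consequence is that the limit law \eqref{density} extends to the whole graph of $E$ over an interval of length $\sqrt t$. Write each $n\geqs1$ as $n=m^2q$ with $q$ squarefree, and let the $\vartheta_q$ be independent and uniformly distributed on $[0,2\pi]$.

\begin{cor}\label{limit cor}
Let $t$ be uniformly distributed on $[T,2T]$. As $T\to\infty$, the random function $u\mapsto\wt E(t+u\sqrt t)$ converges in distribution in $C[0,1]$ to a continuous version of
\begin{equation}\label{process}
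\Big(\frac2\pi\Big)^{1/4}\sum_{n=m^2q}\frac{(-1)^nd(n)}{n^{3/4}}\cos\Big(m\vartheta_q+u\sqrt{2\pi n}-\frac\pi4\Big).
\end{equation}
\end{cor}

The power saving in Theorem \ref{holder thm} also gives information on small values. Tsang \cite{Ts} asked whether there are intervals $[x,x+x^\beta]$ with $\beta>1/4$ for which
\begin{equation}\label{Tsang}
\int_x^{x+x^\beta}|\Delta(t)|\,dt\ll x^{\beta+1/4-\delta}
\end{equation}
with some $\delta>0$. Ivi\'c and Zhai \cite[Section 7]{IZ} observed that such intervals exist trivially when $\beta<1/4$ and do not exist when $1/2<\beta<1$. They left the intermediate range open, while showing that a large enough supply of sign changes would give \eqref{Tsang}. We answer the question affirmatively for every $\beta<1/2$, and with a pointwise bound.

\begin{thm}\label{small thm}
Let $F=E$ or $\Delta$, let $1/4\leqs\beta<1/2$ and put $\delta=(1-2\beta)/100$. For all large $T$ there are $\gg\sqrt T$ disjoint intervals $[x,x+x^\beta]\subset[T,2T]$ throughout which $F(t)\ll T^{1/4-\delta}$.
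\end{thm}

Let us explain where the difficulty lies. By the formulae of Atkinson and Vorono\"i, $\wt F(t)$ is essentially a sum over dyadic $N$ of the real parts of blocks
\[
N^{-3/4}\sum_{N<n\leqs2N}a_ne(\phi(t,n)),
\]
where $|a_n|\leqs d(n)$, $e(x)=e^{2\pi ix}$ and $\phi(t,n)$ is close to a multiple of $\sqrt{nt}$. We want to discard the long blocks uniformly on an interval of length $\sqrt T$. Such an interval holds about $\sqrt N$ independent values of the sum over $n$. The mean square shows that each of these reaches $N^{3/4}$ with probability at most $N^{-1/2}$, up to logarithms. A union bound thus fails by logarithms at every scale, and this is the loss seen in \eqref{maximal}. Since $F$ is increasing apart from a smooth term, we can dispose of those $N$ which are a little larger than $\sqrt T$. What we need, then, is to beat the mean square bound at the level $N^{3/4}$ for all $N$ up to a little beyond $\sqrt T$. For $E(t)$ there is the added complication that, at the top of this range, $\phi(t,n)$ is no longer within $O(1)$ of a multiple of $\sqrt{nt}$.

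For Dirichlet polynomials, a power saving at the level $N^{3/4}$ was obtained by Guth and Maynard \cite{GM}. Recently de Faveri and Pandey \cite{dFP} proved a large values estimate for sums with perturbed square root phases, and used it to improve the sixth and twelfth moments of $\zeta(\tfrac12+it)$. Proposition \ref{large prop} below is an estimate of the same kind, and priority for such estimates belongs to them. We give a complete proof of the version we need, which is short because our points are widely spaced. Following Guth and Maynard, we argue through the additive energy of the set of large values. An $L^4$ bound for the dual sums shows that a set which nearly saturates the mean square has large energy, whilst the boundedness of the coefficients forces its energy to be small.

We have not optimised the exponents, and one expects Theorem \ref{holder thm} to hold with any H\"older exponent below $1/2$. Our arguments say nothing about \eqref{Tsang} at the single value $\beta=1/2$.

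\section{Approximate formulae}

We first set up a common notation. If $F=E$ we put
\[
\phi(t,n)=\frac t\pi\arsinh\sqrt{\frac{\pi n}{2t}}+\frac1{2\pi}\sqrt{2\pi nt+\pi^2n^2},\qquad
b_n=\Big(\frac2\pi\Big)^{1/4}(-1)^nd(n),\qquad c_F=\frac1{\sqrt{2\pi}},
\]
and if $F=\Delta$ we put
\[
\phi(t,n)=2\sqrt{nt},\qquad b_n=\frac{d(n)}{\pi\sqrt2},\qquad c_F=1.
\]
Differentiating gives
\begin{equation}\label{phi exact}
\frac{\partial\phi}{\partial t}(t,n)=\frac1\pi\arsinh\sqrt{\frac{\pi n}{2t}}\qquad(F=E),
\end{equation}
and so in both cases
\begin{equation}\label{phi approx}
\frac{\partial\phi}{\partial t}(t,n)=c_F\sqrt{\frac nt}\,\Big(1+O\Big(\frac nt\Big)\Big).
\end{equation}
Note that $|b_n|\leqs d(n)$. Define
\[
A_N(t)=\sum_{n\leqs N}\frac{b_n}{n^{3/4}}\cos\Big(2\pi\phi(t,n)-\frac\pi4\Big)
\]
and, for the rest of the paper, let
\[
X=T^{24/47},\qquad G=T^{1/4-1/190}.
\]

The next lemma truncates our formulae at $X$, at the price of a small shift in $t$. The smoothing device is a familiar one, see \cite{J Ark} and \cite[Chapter 15]{I book}.

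\begin{lem}\label{approx lem}
Let $T$ be large. For each $t\in[T,3T]$ there is an $s$ with $|s-t|\leqs G$ such that
\[
\wt F(t)=A_X(s)+O(T^{-1/200}).
\]
\end{lem}

\begin{proof}
The truncated Vorono\"i formula \cite[Chapter 3]{I book} gives
\[
\Delta(t)=t^{1/4}A_X(t)+O(T^{1/2+\epsilon}X^{-1/2}).
\]
The error is $O(T^{1/4-1/188+\epsilon})$, so for $F=\Delta$ we can take $s=t$.

For $F=E$ we use Atkinson's formula (\cite{A}, or \cite[Theorem 15.1]{I book}). For $s\asymp T$ this reads
\begin{multline}\label{Atkinson}
E(s)=s^{1/4}\sum_{n\leqs T}\frac{b_n}{n^{3/4}}\,w\Big(\frac{\pi n}{2s}\Big)\cos\Big(2\pi\phi(s,n)-\frac\pi4\Big)\\
-2\sum_{n\leqs Z(s)}\frac{d(n)}{\sqrt n\,\log(s/2\pi n)}\cos\Big(s\log\frac s{2\pi n}-s+\frac\pi4\Big)+O((\log T)^2),
\end{multline}
where
\[
w(z)=\frac{\sqrt z}{(1+z)^{1/4}\arsinh\sqrt z},\qquad Z(s)=\frac s{2\pi}+\frac T2-\sqrt{\frac{T^2}4+\frac{Ts}{2\pi}}.
\]
Fix a smooth function $\omega\geqs0$ supported in $[0,1]$ with integral $1$, and put
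\[
E_\pm(t)=\int_0^1\omega(u)E(t\pm Gu)\,du.
\]
Since $|\zeta|^2\geqs0$ we have $E'(s)\geqs-O(\log T)$, and hence
\begin{equation}\label{sandwich}
E_-(t)-O(G\log T)\leqs E(t)\leqs E_+(t)+O(G\log T).
\end{equation}

We insert \eqref{Atkinson} into $E_\pm(t)$. As $Z(s)\asymp T$ and $Z'(s)\ll1$, we may replace $Z(t\pm Gu)$ by $Z(t)$ with an error $O(GT^{-1/2+\epsilon})$. For $n\leqs Z(t)$ we have $\log(s/2\pi n)\gg1$. Thus in the second sum the phase has derivative $\gg G$ with respect to $u$, and its higher derivatives are bounded. Repeated integration by parts shows that this sum contributes $O(1)$.

In the first sum, by \eqref{phi exact}, the phase has derivative $\asymp G\sqrt{n/T}$ with respect to $u$, and its higher derivatives are $O(G^2/T)$. For $n>X$ we have $G\sqrt{n/T}\geqs T^{1/188-1/190}$, so these terms also contribute $O(1)$. For $n\leqs X$ we use $w(z)=1+O(z)$, at a total cost of $O(T^{-3/4}X^{5/4}\log X)=O(1)$. We may also replace $s^{1/4}$ by $t^{1/4}$, at a cost of $O(GT^{-3/4}X^{1/4}\log X)=O(1)$. Therefore
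\[
E_\pm(t)=t^{1/4}\int_0^1\omega(u)A_X(t\pm Gu)\,du+O((\log T)^2).
\]
By \eqref{sandwich}, $\wt E(t)$ lies between the minimum and maximum of $A_X$ on $[t-G,t+G]$, up to an error $O(T^{-1/190}\log T)$. Since $A_X$ is continuous, the lemma follows.
\end{proof}

\section{Large values of sums with square root phases}

In this section $N\geqs2$ and $0\leqs\theta\leqs1/100$. We put
\[
\lambda(u)=\frac1{\sqrt\theta}\arsinh\sqrt{\frac{\theta u}N},\qquad \kappa(z)=\frac{\sinh^2(\sqrt\theta z)}\theta,
\]
interpreted as $\sqrt{u/N}$ and $z^2$ when $\theta=0$. Thus $z=\lambda(u)$ is equivalent to $u=N\kappa(z)$. For $N\leqs u\leqs2N$ we have
\begin{equation}\label{lambda}
\tfrac9{10}\leqs\lambda(u)\leqs\tfrac32,\qquad\lambda'(u)\asymp N^{-1},\qquad-\lambda''(u)\asymp N^{-2},
\end{equation}
and for $1/2\leqs z\leqs2$ and $j\geqs0$ we have
\begin{equation}\label{kappa}
\kappa'(z)\geqs1,\qquad\kappa''(z)\geqs2,\qquad\frac{d^j}{dz^j}\big(\kappa(z)-z^2\big)\ll_j\theta.
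\end{equation}
We consider sums
\[
D(x)=\sum_{N<n\leqs2N}a_ne(x\lambda(n)),\qquad|a_n|\leqs1.
\]

\begin{prop}\label{large prop}
Suppose that $1\leqs M\leqs P\leqs N^{1/2}$ and $\theta NM\leqs P$. Let $W$ be a set of $R$ points in an interval of length $NM$, any two of which differ by at least $P$. Suppose that $|D(x)|\geqs U>0$ for all $x\in W$, and put $Q=N^2/U^2$. Then
\[
R\ll_\epsilon N^\epsilon\big(Q+P^{1/2}M^{3/2}Q^{5/2}N^{-1}+M^{3/4}Q^{3/2}N^{-1/4}\big).
\]
\end{prop}

For comparison, the mean value theorem gives $R\ll MQ$. When $U=N^{3/4}$ and $M,P$ are small powers of $N$, the proposition saves a factor of about $M^{1/4}$.

For the proof we may assume that $R\geqs1$ and, after multiplying the $a_n$ by unimodular factors, that $W\subset[0,NM]$. We fix $0<\epsilon<1/2$, allow implied constants to depend on $\epsilon$, and set $H=PN^\epsilon$, so that $M\leqs H\leqs N$. The relevant additive energy is
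\[
\mc N=\#\{(x_1,x_2,x_3,x_4)\in W^4:|x_1+x_2-x_3-x_4|\leqs H\}.
\]
We shall repeatedly use the elementary inequality
\begin{equation}\label{Sobolev}
\sup_J|v|^k\ll|J|^{-1}\int_J|v|^k+|J|^{k-1}\int_J|v'|^k,\qquad k=2,4,
\end{equation}
for a smooth function $v$ on an interval $J$.

\subsection{The additive energy}
The first step in the following lemma, which bounds $\mc N$ by a third moment over differences of frequencies, is taken from Guth--Maynard \cite{GM}.

\begin{lem}\label{energy lem}
We have $\mc N\ll N^\epsilon(PQR^3/N+Q^2R)$.
\end{lem}

\begin{proof}
Fix a non-negative Schwartz function $\Phi$ such that $\Phi\geqs1$ on $[-2,2]$ and $\wh\Phi$ is supported in $[-1,1]$. For any real $\sigma$, applying \eqref{Sobolev} on unit intervals gives
\[
U^2\,\#\{x\in W:|x-\sigma|\leqs H\}\ll\int_{-\infty}^\infty\Phi\Big(\frac{x-\sigma}H\Big)\big(|D(x)|^2+|D'(x)|^2\big)dx.
\]
We expand the squares, put $\sigma=x_1+x_2-x_3$ and sum over $x_1,x_2,x_3\in W$. The coefficients of $D$ and $D'$ are bounded. So, writing $S(\xi)=\sum_{x\in W}e(x\xi)$, we obtain
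\begin{equation}\label{third moment}
U^2\mc N\ll H\sum_{\substack{N<n,n'\leqs2N\\|\lambda(n)-\lambda(n')|\leqs1/H}}|S(\lambda(n)-\lambda(n'))|^3.
\end{equation}
The terms $n=n'$ contribute $O(HNR^3)$ to the right hand side.

For the other terms, cover $[-1/H,1/H]$ by non-overlapping intervals $J\subset[-2/H,2/H]$ of length $1/(NM)$. We claim that each $J$ contains $\lambda(n)-\lambda(n')$ for $O(N/M)$ pairs with $n\ne n'$. Put $\ell=n-n'$. By \eqref{lambda} we have $|\lambda(n)-\lambda(n')|\asymp|\ell|/N$. As $|J|\leqs1/N$, the non-zero values of $|\ell|$ which occur for a given $J$ are all of the same order of magnitude, and they are $O(N/H)=O(N/M)$. For fixed $\ell$ the function $\lambda(u)-\lambda(u-\ell)$ is monotonic with derivative of size $\asymp|\ell|/N^2$, so there are $O(1+N/(M|\ell|))$ choices of $n$. Summing over $\ell$ proves the claim.

By the Cauchy--Schwarz inequality, the terms $n\ne n'$ therefore contribute
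\begin{equation}\label{off diag}
\ll\frac{HN}M\Big(\sum_J\sup_J|S|^2\Big)^{1/2}\Big(\sum_J\sup_J|S^2|^2\Big)^{1/2}.
\end{equation}
Now let $v(\xi)=\sum_ie(y_i\xi)$ be any finite sum with $|y_i|\leqs2NM$. By \eqref{Sobolev},
\begin{align*}
\sum_J\sup_J|v|^2&\ll NM\int_{-\infty}^\infty\Phi(H\xi)\Big(|v(\xi)|^2+\frac{|v'(\xi)|^2}{(NM)^2}\Big)d\xi\\
&\ll\frac{NM}H\,\#\{(i,i'):|y_i-y_{i'}|\leqs H\}.
\end{align*}
For $v=S$ the number of such pairs is $O(N^\epsilon R)$, by the spacing of $W$. For $v=S^2$ it is $\mc N$. Hence \eqref{off diag} is $\ll N^2(N^\epsilon R\mc N)^{1/2}$, and \eqref{third moment} becomes
\[
\mc N\ll HQR^3/N+Q(N^\epsilon R\mc N)^{1/2}.
\]
This gives the lemma.
\end{proof}

\subsection{The dual sums}
Fix a smooth function $\psi\geqs0$ which is supported in $(1/2,2)$ and equal to $1$ on $[9/10,3/2]$. For $m\in\mathbb Z$ let
\[
k_m(x)=\int\psi(z)\kappa'(z)\,e\big(xz-mN\kappa(z)\big)dz.
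\]

\begin{lem}\label{dual lem}
Let $1\leqs|m|\leqs2M$ and let $v(x)=\sum_{x'\in W}c_{x'}k_m(x-x')$ with $|c_{x'}|\leqs1$. Then
\[
\sum_{x\in W}|v(x)|^4\ll\frac{\mc N}{|m|N}.
\]
\end{lem}

\begin{proof}
By \eqref{Sobolev} it is enough to bound the integrals of $|v|^4$ and $|v'|^4$ over $\mathbb R$. Let $b(z)=\psi(z)\kappa'(z)$. The function $v'$ has the same shape as $v$, with $2\pi izb(z)$ in place of $b(z)$, so we treat only $v$. We have
\[
\int|v|^4\leqs\sum_{x_1,\dots,x_4\in W}|\mc I|,\qquad
\mc I=\int k_m(x-x_1)k_m(x-x_2)\ol{k_m(x-x_3)k_m(x-x_4)}\,dx.
\]
The second derivative test and \eqref{kappa} give $\|k_m\|_\infty\ll(|m|N)^{-1/2}$, whilst $\|k_m\|_2\ll1$ by Plancherel's theorem. Thus
\[
|\mc I|\leqs\|k_m\|_4^4\ll(|m|N)^{-1}.
\]
This suffices for the quadruples in which $\sigma=x_1+x_2-x_3-x_4$ satisfies $|\sigma|\leqs H$.

Suppose now that $|\sigma|>H$. By Parseval's identity,
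\[
\mc I=\iiint b(z_1)b(z_2)\ol{b(z_3)b(z_4)}\;e\Big(-\sum_{i=1}^4\eta_i\big(x_iz_i+mN\kappa(z_i)\big)\Big)dz\,d\alpha\,d\beta,
\]
where $(\eta_i)=(1,1,-1,-1)$ and $(z_i)=(z,z+\alpha+\beta,z+\alpha,z+\beta)$. Fix $\alpha$ and $\beta$, which are bounded. Then $\sum\eta_ix_iz_i$ equals $\sigma z$ plus a constant, and $\sum\eta_iz_i^2=2\alpha\beta$ does not depend on $z$. By \eqref{kappa}, the integrand is therefore $e(-\sigma z)$ times a compactly supported function of $z$ whose $j$th derivative is
\[
\ll_j(1+\theta|m|N)^j\ll_jP^j.
\]
Integrating by parts $j$ times gives $\mc I\ll_j(P/H)^j=N^{-j\epsilon}$. There are at most $R^4\ll N^4$ quadruples, so for large enough $j$ their total is $O(N^{-2})$. This is acceptable since $\mc N\geqs1$.
\end{proof}

\subsection{Proof of Proposition \ref{large prop}}
We begin as in the Hal\'asz--Montgomery method. Choose unimodular $c_x$ with $c_xD(x)=|D(x)|$. Summing over $x\in W$ and applying the Cauchy--Schwarz inequality in $n$, we find that
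\[
R^2U^2\ll N\sum_{n\geqs1}\psi(\lambda(n))\Big|\sum_{x\in W}c_xe(x\lambda(n))\Big|^2.
\]
Poisson summation and the substitution $u=N\kappa(z)$ give
\[
\sum_{n\geqs1}\psi(\lambda(n))e(x\lambda(n))=N\sum_{m\in\mathbb Z}k_m(x).
\]
Consequently
\[
\frac{R^2}Q\ll\sum_{m\in\mathbb Z}\Big|\sum_{x,x'\in W}c_x\ol{c_{x'}}\,k_m(x-x')\Big|.
\]
As $k_0(x)\ll(1+|x|)^{-2}$, the term $m=0$ is $O(R)$. If $|m|>2M$ and $|x|\leqs NM$, then the phase in $k_m(x)$ has derivative of size at least $|m|N/2$, and so $k_m(x)\ll(|m|N)^{-10}$. These terms contribute $O(1)$. For the remaining $m$ we use H\"older's inequality and Lemma \ref{dual lem}. This gives
\[
\frac{R^2}Q\ll R+\sum_{1\leqs m\leqs2M}R^{3/4}\Big(\frac{\mc N}{mN}\Big)^{1/4}\ll R+\Big(\frac{R^3M^3\mc N}N\Big)^{1/4}.
\]
Hence either $R\ll Q$ or $R^5\ll Q^4M^3\mc N/N$. In the second case Lemma \ref{energy lem} shows that
\[
R^2\ll N^\epsilon PM^3Q^5N^{-2}\qquad\text{or}\qquad R^4\ll N^\epsilon M^3Q^6N^{-1},
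\]
and the proposition follows.\qed

\section{Modulus of continuity: proof of Theorem \ref{holder thm}}

\subsection{Linearising the phase}
On a short enough range the phase $\phi(t,n)$ is essentially linear in $\sqrt t$, with frequencies of the kind considered above. Subdividing accordingly leads to the following bound. It is important here that no factor $T^\epsilon$ or $\log T$ is lost when $N$ is small.

\begin{prop}\label{window prop}
Let $1\leqs N\leqs X$ and $|a_n|\leqs d(n)$. Let $\mc T\subset[T/2,4T]$ be a set of points, any two of which differ by at least $\sqrt T$, such that
\[
\Big|\sum_{N<n\leqs2N}a_ne(\phi(t,n))\Big|\geqs N^{37/50}\qquad(t\in\mc T).
\]
Then $\#\mc T\ll\sqrt T\,N^{-1/100}$.
\end{prop}

\begin{proof}
Trivially $\#\mc T\ll\sqrt T$, so we may assume that $N$ is large. Put
\[
M=N^{1/6},\qquad P=4N^{5/24},
\]
and note that $T\geqs N^{47/24}$. Write $t=y^2$ and divide the range of $y$ into intervals $[y_0,y_0+\frac12M\sqrt N]$ with $y_0^2\geqs T/2$. Since $M\sqrt N=N^{2/3}\leqs\sqrt T$, we need $O(\sqrt TN^{-2/3})$ of these. It is thus enough to show that each contains $O(N^{2/3-1/100})$ of our points.

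Fix such an interval. Let $\theta=\pi N/(2y_0^2)$ if $F=E$, and $\theta=0$ if $F=\Delta$. Then $\theta\leqs\pi N^{-23/24}$, so that $\theta\leqs1/100$ and $\theta NM\leqs P$. By \eqref{phi exact}, the derivative of $\phi(y^2,u)$ with respect to $y$ at $y_0$ is exactly $2c_F\sqrt N\lambda(u)$. We therefore write
\[
\phi(y^2,u)=\phi(y_0^2,u)+x\lambda(u)+\rho(y,u),\qquad x=2c_F\sqrt N(y-y_0).
\]
If $F=\Delta$ then $\rho=0$. If $F=E$ then
\[
\frac{\partial^2}{\partial u\,\partial y}\phi(y^2,u)=\frac1{\sqrt{2\pi u}}\Big(1+\frac{\pi u}{2y^2}\Big)^{-1/2},
\]
and for $N\leqs u\leqs2N$ the $y$-derivative of this is $O(N^{1/2}T^{-3/2})$. Taylor's theorem gives
\[
N\frac{\partial\rho}{\partial u}\ll N^{3/2}T^{-3/2}(y-y_0)^2\ll N^{17/6}T^{-3/2}\ll1.
\]
So in both cases partial summation shows that
\[
\sum_{N<n\leqs2N}a_ne(\phi(y^2,n))\ll|D_{2N}(x)|+\frac1N\int_N^{2N}|D_u(x)|\,du,
\]
where
\[
D_u(x)=\sum_{N<n\leqs u}a_ne(\phi(y_0^2,n))\,e(x\lambda(n)).
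\]

Let $W$ be the set of values of $x$ coming from points of $\mc T$ in the chosen interval. Then $W\subset[0,NM]$. The corresponding values of $y$ differ by at least $1/4$, so the points of $W$ differ by at least $\sqrt N/6\geqs P$. Summing the last inequality over $W$, we find a single $u$ for which
\[
\sum_{x\in W}|D_u(x)|\geqs c_0N^{37/50}\,\#W,
\]
with $c_0>0$ absolute. The points with $|D_u(x)|<\frac12c_0N^{37/50}$ account for at most half of this lower bound. After a dyadic division of the others we obtain $U\gg N^{37/50}$ and $W'\subset W$ such that $|D_u|\geqs U$ on $W'$ and
\[
N^{37/50}\,\#W\ll U\,\#W'\log N.
\]

We now divide the coefficients by $\max_{n\leqs2N}d(n)\ll N^\epsilon$ and apply Proposition \ref{large prop} to $W'$. The resulting bound for $U\,\#W'$ decreases with $U$. We may therefore evaluate it at $U\asymp N^{37/50}$, where $Q\ll N^{13/25+2\epsilon}$. After renaming $\epsilon$, this gives
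\begin{align*}
\#W&\ll N^\epsilon\big(N^{13/25}+N^{5/48+1/4+13/10-1}+N^{1/8+39/50-1/4}\big)\\
&=N^{2/3+\epsilon}\big(N^{-11/75}+N^{-1/80}+N^{-7/600}\big).
\end{align*}
For small $\epsilon$ this is $O(N^{2/3-1/100})$, as required.
\end{proof}

\subsection{Summing the blocks}
Let $N$ run over the numbers $2^iL<X$ with $i\geqs0$, and write
\[
A_X=A_L+\sum_NB_N,\qquad B_N=A_{\min(2N,X)}-A_N.
\]
To each $N$ we attach the two sums
\[
S_{N,\nu}(s)=\sum_{N<n\leqs\min(2N,X)}b_n(n/N)^{-\nu}e(\phi(s,n)),\qquad\nu=\tfrac14,\tfrac34.
\]
Let $I_j^*$ be the interval $I_j$ extended by $\sqrt T$ at each end. We call $j$ \emph{bad} if $|S_{N,\nu}(s)|\geqs N^{37/50}$ for some $N$, some $\nu$ and some $s\in I_j^*$, and \emph{good} otherwise. As $j$ runs through a residue class modulo $6$, the intervals $I_j^*$ are at least $\sqrt T$ apart. Proposition \ref{window prop} therefore shows that the number of bad $j$ is
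\[
\ll\sqrt T\sum_NN^{-1/100}\ll\sqrt TL^{-1/100}.
\]

Let $j$ be good and $s\in I_j^*$. Then
\begin{equation}\label{block}
|B_N(s)|\leqs N^{-3/4}|S_{N,3/4}(s)|\leqs N^{-1/100}.
\end{equation}
By \eqref{phi approx} and the inequality $N^2/T\leqs N^{1/24}$ we also have
\[
B_N'(s)\ll T^{-1/2}N^{-1/4}\Big(|S_{N,1/4}(s)|+\frac{N^2\log2N}T\Big)\ll T^{-1/2}N^{1/2-1/100},
\]
whilst trivially $A_L'(s)\ll LT^{-1/2}$. Hence, for $s,s'\in I_j^*$ and $h=|s-s'|/\sqrt T$,
\begin{equation}\label{A holder}
A_X(s)-A_X(s')\ll Lh+\sum_NN^{-1/100}\min(1,h\sqrt N)\ll Lh+h^{1/50}.
\end{equation}
If $|s-s'|\leqs G$ then the right hand side is $O(T^{-1/200})$, because $L\leqs T^{1/4}$. Thus the shift in Lemma \ref{approx lem} can be removed, and
\begin{equation}\label{no shift}
\wt F(t)=A_X(t)+O(T^{-1/200})\qquad(t\in I_j).
\end{equation}
Theorem \ref{holder thm} follows from \eqref{A holder} and \eqref{no shift}.\qed

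\medskip
For later use we note that \eqref{block} and \eqref{no shift} also give, for good $j$,
\begin{equation}\label{short sum}
\wt F(t)=A_L(t)+O(L^{-1/100})\qquad(t\in I_j).
\end{equation}

\section{Proofs of Theorems \ref{sign thm} and \ref{small thm}}

For $t\in[T,2T]$ let $j(t)=\lfloor(t-T)/\sqrt T\rfloor$, so that $[t,t+2\sqrt T]\subset I_{j(t)}$. The set of $t$ for which $j(t)$ is bad has measure $O(TL^{-1/100})$.

\subsection{The limiting process}
We start with Corollary \ref{limit cor}, which will be used for the second part of Theorem \ref{sign thm}. Take $F=E$ and fix $L$. For $n\leqs L$ and $0\leqs u\leqs1$ we have
\[
2\pi\phi(t+u\sqrt t,n)=\sqrt{8\pi nt}+u\sqrt{2\pi n}+O_L(T^{-1/2}).
\]
The square roots of the squarefree integers are linearly independent over $\mathbb Q$. By Weyl's criterion, the angles $\sqrt{8\pi qt}$ with $q\leqs L$ squarefree thus become independent and uniform modulo $2\pi$ as $T\to\infty$. It follows that $A_L(t+u\sqrt t)$ converges in distribution to the part of \eqref{process} with $n\leqs L$.

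For each $u$ the terms of \eqref{process} are orthogonal, and $\sum d(n)^2n^{-3/2}<\infty$, so the series converges in mean square. Letting $L\to\infty$ and using \eqref{short sum}, we see that the finite dimensional distributions of $\wt E(t+u\sqrt t)$ converge to those of \eqref{process}. Finally, for any $\eta>0$, Theorem \ref{holder thm} with $L=h^{-1/2}$ gives
\[
\lim_{h\to0}\limsup_{T\to\infty}\frac1T\,\mu\Big(t\in[T,2T]:\sup_{\substack{u,u'\in[0,1]\\|u-u'|\leqs h}}|\wt E(t+u\sqrt t)-\wt E(t+u'\sqrt t)|>\eta\Big)=0.
\]
Together with the convergence at $u=0$, this is the usual criterion for tightness in $C[0,1]$. The corollary follows.

\subsection{Intervals without zeros}
Fix $0<h\leqs1$, take $L=h^{-1/2}$, and let $T$ be large in terms of $h$. By Theorem \ref{holder thm} there is an absolute constant $C_1$ such that
\begin{equation}\label{oscillation}
|\wt E(s)-\wt E(t)|\leqs C_1h^{1/50}\qquad(t\leqs s\leqs t+h\sqrt T)
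\end{equation}
for all $t\in[T,2T]$ outside a set of measure at most $C_1h^{1/200}T$. If \eqref{oscillation} holds and $E$ vanishes somewhere in $[t,t+h\sqrt T]$, then $|\wt E(t)|\leqs C_1h^{1/50}$. By \eqref{density} the set of such $t$ has measure $O(h^{1/50}T)$. This proves the first assertion of Theorem \ref{sign thm}.

By Corollary \ref{limit cor}, $p$ is the density of the series \eqref{process} at $u=0$, and this has mean zero. Hence $p$ has positive mass on both half-lines, and we can choose $a>0$ so that each of $(2a,\infty)$ and $(-\infty,-2a)$ has mass at least $3a$. Now fix $h$ so small that $C_1h^{1/200}\leqs a$. By \eqref{density} and \eqref{oscillation}, for either sign and all large $T$, the set of $t\in[T,2T-\sqrt T]$ such that
\[
\pm\wt E(s)\geqs a\qquad(t\leqs s\leqs t+h\sqrt T)
\]
has measure at least $aT$. This set contains $\gg\sqrt T$ points which are at least $2\sqrt T$ apart. The second assertion of Theorem \ref{sign thm} follows with $c=\min(a,h)$.

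To deduce Corollary \ref{gap cor}, note first that $E$ is real analytic and not identically zero, so it has finitely many zeros in $[T,2T]$. By \eqref{both signs}, these zeros cut $[T,2T]$ into pieces of length $O(\sqrt T)$, which gives both upper bounds. It also shows that each piece contains only $O(1)$ of the intervals in Theorem \ref{sign thm}. There are therefore $\gg\sqrt T$ gaps of length at least $c\sqrt T$, which gives both lower bounds.

\subsection{Small values}
It remains to prove Theorem \ref{small thm}. Between a positive and a negative value of $F$ there is a point $x$ at which $F$ either vanishes or jumps across zero. The function $E$ is continuous, and the jumps of $\Delta$ in $[T,2T]$ are $O(T^\epsilon)$. By \eqref{both signs} we can therefore find at least $c_1\sqrt T$ points $x\in[T,2T-2\sqrt T]$, any two at least $2\sqrt T$ apart, at which
\[
\wt F(x)\ll T^{-1/5}.
\]
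Here $c_1>0$ is absolute. The indices $j(x)$ are distinct, so if $L$ is a sufficiently large absolute constant then at least half of them are good.

Take such an $x$ and let $x\leqs t\leqs x+x^\beta$. Since $x^\beta<2\sqrt T$ we have $t\in I_{j(x)}$, and Theorem \ref{holder thm} gives
\[
\wt F(t)\ll T^{-1/5}+T^{(\beta-1/2)/50}+T^{-1/200}\ll T^{-\delta},
\]
because $\delta=(1/2-\beta)/50\leqs1/200$. The intervals $[x,x+x^\beta]$ are disjoint and lie in $[T,2T]$, so Theorem \ref{small thm} is proved.

\end{document}
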